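\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\hat}{\widehat}

\begin{document}
\title{Roughening of the confining string}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Confined quarks are believed to be joined by a string of flux, which changes from rigid to rough inside the confining phase. For the gauge group $\zz_2$ in three dimensions, this is the roughening conjecture for the Ising model. This article proves that the rough phase exists when the couplings are sufficiently anisotropic. For three-dimensional $U(1)$ and $\zz_N$ lattice gauge theories with the Wilson action, there is an open set of couplings where the area law holds, a kink in the string costs no energy, and the mean square width of the string grows logarithmically. Consequently, the nearest-neighbor Ising model on $\zz^3$, with a large but finite coupling in one direction, has a roughening transition inside its ordered phase. The main tool is a correlation inequality for height functions that tolerates rare defects of arbitrary shape.
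\end{abstract}

\maketitle

\section{Introduction}

Wilson's criterion for quark confinement \cite{wilson} asks that the expectation of a large loop be exponentially small in the enclosed area. This {\it area law} was proved at strong coupling by Osterwalder and Seiler \cite{os}, and in a wider range for large gauge groups by Cao, Nissim and Sheffield \cite{cns}. For three-dimensional $U(1)$ theory it holds at every coupling, by the work of G\"opfert and Mack \cite{gm} for the Villain action and a recent preprint of Tomar \cite{tomar} for the Wilson action. Chatterjee \cite{chatterjee} showed that it follows, by way of center symmetry, from exponential decay of correlations under arbitrary boundary conditions. These theorems bound the energy of a quark-antiquark pair. They do not describe the object that carries the energy.

In physics, that object is a string of flux, which sweeps out a surface spanning the loop. At strong coupling the surface is pinned by the lattice, and is flat apart from small excitations. The string of a continuum theory has no lattice to pin it, so it should be {\it rough}: its transverse modes should be massless, and its mean square width should grow like the logarithm of its length. It was therefore predicted around 1980 that there is a {\it roughening transition} inside the confining phase \cite{ipz, hhh, lmw}. The transition is invisible in the bulk, and it is the accepted reason why strong coupling series for the string tension cannot be continued to weak coupling. To my knowledge, no lattice gauge theory has been proved to have a rough confining phase.

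For the gauge group $\zz_2$ in three dimensions, the flux surface is the interface of the dual Ising model \cite{wegner}, and the question is older. Dobrushin \cite{dob72} proved that this interface is rigid at low temperature. Van Beijeren \cite{vb} proved that it is rigid whenever the two-dimensional model is ordered, and a corresponding bound on the step free energy was given by Bricmont, Fontaine and Lebowitz \cite{bfl}. A rough phase was predicted by Weeks, Gilmer and Leamy \cite{wgl}, and its existence is a well-known open problem; see \cite{gl} for a discussion.

The rigorous theory of roughness has concerned effective models, in which the surface is the graph of a function. Fr\"ohlich and Spencer \cite{fs} proved roughness for the discrete Gaussian and solid-on-solid (SOS) models at high temperature. New proofs and extensions were found by Lammers \cite{lammers}, Aizenman, Harel, Peled and Shapiro \cite{ahps}, and van Engelenburg and Lis \cite{vel}. The SOS model is the limit of the Ising interface when the vertical coupling becomes infinite. It is not easy to move away from this limit. At any finite coupling, overhangs and nearby bubbles can change the weight of a cliff by a factor that is exponential in its height, and a rough surface has cliffs of every height.

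This paper proves that the rough phase exists in the actual models, at finite anisotropic couplings. It treats the gauge groups $U(1)$ and $\zz_N$ in three dimensions, and hence also the Ising model. The results are unconditional. They do not reach isotropic couplings or non-Abelian groups, and they do not bear on the area law at weak coupling in four dimensions. Those problems remain open.

\section{Definitions and results}

We begin with the model, and then state the results for the string and for the Ising interface.

\subsection{Lattice gauge theories}
Let $G$ be either $U(1)$ or the group $\zz_N$ of $N$th roots of unity, where $N\ge2$. We think of the third coordinate of $\zz^3$ as height. Plaquettes will be called {\it faces}, and regarded as closed unit squares in $\rr^3$. Each face is horizontal or vertical. Fix $\lambda,\beta>0$, and put $\beta_p=\lambda$ for horizontal faces $p$ and $\beta_p=\beta$ for vertical ones. (For recent work on the bulk properties of anisotropic theories, see \cite{shen}.)

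Let $\Delta\subseteq\rr^2$ be a rectangle with integer corners. A configuration $g$ assigns an element of $G$ to each oriented edge in $\Delta\times[-M,M]$, reversed edges receiving inverse elements. Let $g_p$ be the product around $p$. The lattice gauge theory is the probability measure whose density with respect to Haar measure is proportional to
\[
\exp\Bigl(\sum_p\beta_p\Re g_p\Bigr).
\]
We always let $M\to\infty$. All estimates are uniform in $\Delta$, so they hold in infinite volume as well.

\subsection{Wilson loops and flux surfaces}
Edges of $\zz^2$ will be called {\it links}, and unit squares of $\zz^2$ will be called {\it cells}. Take a rectangle $\Lambda=[0,T]\times[0,L]\subseteq\Delta$, with $T$ and $L$ positive integers. Let $b$ assign an integer to each link in the boundary of $\Lambda$. Lift every such link $e$ to height $b(e)$, and join the lifted links by vertical segments. This gives a loop $\gamma_b$. Let $W(b)$ be the expectation of the product of the edge variables along $\gamma_b$. Thus $W(0)$ is the usual rectangular Wilson loop expectation.

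The characters of $G$ are $g\mapsto g^k$, where $k$ lies in $\zz$ or $\zz/N\zz$. Let
\[
v_\beta(k):=\frac{\int_G g^{k}e^{\beta\Re g}\,dg}{\int_G e^{\beta\Re g}\,dg}.
\]
A {\it chain} $m$ assigns such a {\it flux} $k=m_p$ to each oriented face, only finitely many being nonzero. We identify a chain with the union of the faces that carry nonzero flux when this causes no confusion. Put $q(m):=\prod_p v_{\beta_p}(m_p)$. Expanding in characters gives
\begin{align}\label{flux}
W(b)=\frac{\sum_{\partial m=\gamma_b}q(m)}{\sum_{\partial m=0}q(m)},
\end{align}
where the sums are over chains in $\Delta\times[-M,M]$, and $M\to\infty$.

The terms of \eqref{flux} are positive. So we may take $b=0$ and choose a random chain with boundary $\gamma_0$, with probability proportional to $q(m)$. Its connected component containing $\gamma_0$ is the {\it flux surface} $\Gamma$. This surface has at least one horizontal face over each cell $x$ of $\Lambda$. Choose one of them uniformly at random, independently for each $x$, and let $h_x$ be its height.

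\subsection{The string is rough}
Take integers $0<y_1<\cdots<y_k<L$, and suppose that the $k+1$ gaps into which they divide $[0,L]$ all have length at least $\ell\ge3$. Let $b(e)$ be the number of $y_i$ that are smaller than the second coordinate of the midpoint of $e$. We call this $b$ a {\it staircase} with $k$ steps and spacing $\ell$. If the first coordinate is time, then $\gamma_b$ describes a static pair whose separation is $L$ along one axis and $k$ along the other.

\begin{thm}\label{main1}
There is a number $\beta_0$, depending only on $G$, such that for every $\beta\ge\beta_0$ there are positive constants $\lambda_0$ and $C$ with the following properties. Let $0<\lambda\le\lambda_0$, and let $\Lambda\subseteq\Delta$ be arbitrary. Then for every $b$,
\begin{align}\label{area}
0<W(b)\le W(0)\le e^{-LT}.
\end{align}
If $b$ is a staircase with $k$ steps and spacing $\ell$, then
\begin{align}\label{kink}
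W(b)\ge W(0)\exp\Bigl(-Ck\Bigl(\frac{T\log\ell}{\ell}+\ell\Bigr)\Bigr).
\end{align}
\end{thm}

The first bound is the area law. To interpret the second, take equally spaced steps and let $T\to\infty$. For $1\le k\le L/6$, the quark potential at separation $(L,k)$ exceeds the potential at separation $(L,0)$ by at most
\[
C\,\frac{k^2}{L}\log\frac Lk.
\]
A rigid string would pay an amount proportional to $k$. Thus the energy of a kink vanishes, and the string tension, as a function of direction, has no cusp on the axis.

The second main result is the logarithmic broadening predicted by L\"uscher, M\"unster and Weisz \cite{lmw}.

\begin{thm}\label{main2}
The numbers $\beta_0$ and $\lambda_0$ in Theorem \ref{main1} can be chosen so that the following also holds. There are positive constants $c$, $C$ and $r_0$, depending only on $G$ and $\beta$, such that for every cell $x$ of $\Lambda$ at distance $r\ge r_0$ from the boundary of $\Lambda$,
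\[
\max_{k\in\zz}\pp(h_x=k)\le\frac{C}{\sqrt{\log r}},\qquad c\log r\le\ee(h_x^2)\le C\log r.
\]
\end{thm}

\subsection{The Ising model}
Place Ising spins in the unit cubes of $\zz^3$. Let the coupling be $J$ between horizontal neighbors and $J'$ between vertical neighbors, with the inverse temperature absorbed in these numbers. Let $\mu^+$ and $\mu^-$ be the plus and minus states. Let $\mu_\Lambda$ be the limit as $M\to\infty$ of the measure in $\Lambda\times[-M,M]$ with Dobrushin boundary conditions, that is, plus above height $0$ and minus below. Here $\Lambda$ may be any rectangle with integer corners.

\begin{cor}\label{ising}
There is a number $J_0>0$ such that for every $0<J\le J_0$ and all sufficiently large $J'$, we have $\mu^+\ne\mu^-$, and
\[
\mu_\Lambda\to\tfrac12(\mu^++\mu^-)\quad\text{as }\Lambda\uparrow\rr^2.
\]
Moreover, the interface satisfies Theorem \ref{main2}, and the step free energy is zero.
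\end{cor}

Keep $J'$ fixed and increase $J$. The model stays ordered, by Griffiths' inequalities. Once $J$ exceeds the critical coupling of the square lattice, van Beijeren's inequality \cite{vb} shows that the limit of $\mu_\Lambda$ is not translation invariant. So the interface undergoes a roughening transition inside the ordered phase.

\subsection{Ideas of the proof}
We write the law of $h$ as an SOS model with defects, whose weights are nonnegative. A defect may be far heavier than the SOS configuration that it replaces. However, its weight is small after summing over all the gradients involved. So the Fourier transform of the model is a small perturbation of an XY-type model, and is still a positive measure. In this measure we hide the defects inside a sparse random set of links. Outside that set, Ginibre's inequality applies. The outcome is a comparison with the XY and Villain models, to which the theorems of Fr\"ohlich and Spencer apply.

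Several ingredients are borrowed. Lemma \ref{ginibre} is a variant of Ginibre's argument \cite{ginibre}, and its Gaussian case is an inequality of Regev and Stephens-Davidowitz \cite{rsd}. The idea of comparing a randomly diluted XY model with an annealed one is due to Dario and Garban \cite{dg}, who used Wells' inequality. Lemma \ref{doblmm} is Dobrushin's induction \cite{dob96}. The device that makes cluster weights nonnegative in Section \ref{heightsec} comes from \cite{dks}. The new points are Proposition \ref{compare}, and the observation that the flux surface fits its hypotheses.

\section{Positive definite functions}

Let $E$ be a finite set. For a summable function $w$ on $\zz^E$, let
\[
\hat w(\theta):=\sum_n w(n)e^{in\cdot\theta},\qquad\theta\in(\rr/2\pi\zz)^E.
\]
We say that $\hat w$ is {\it positive definite} if $w$ is even and nonnegative. This class is closed under sums and products.

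A subgroup $\ml\subseteq\zz^E$ is {\it primitive} if $\zz^E/\ml$ is torsion-free. In that case the set $\tor$ of all $\theta$ with $n\cdot\theta=0$ for all $n\in\ml$ is a connected torus. For even $w$ and $a\in\zz^E$,
\begin{align}\label{poisson}
w(a+\ml):=\sum_{n\in a+\ml}w(n)=\int_\tor\hat w(\theta)\cos(a\cdot\theta)\,d\theta,
\end{align}
where $d\theta$ is normalized Haar measure. Given $\ml$ and $a$, define for any strictly positive continuous function $\Phi$
\[
\rho(\Phi):=\frac{\int_\tor\Phi(\theta)\cos(a\cdot\theta)\,d\theta}{\int_\tor\Phi(\theta)\,d\theta}.
\]

We call a function $u$ on the circle {\it ferromagnetic} if it is strictly positive and positive definite, and $u(s-t)u(s+t)$ is a positive semidefinite kernel in $(s,t)$. The constant $1$ is ferromagnetic. So are the XY weight $e^{\tau\cos\theta}$, for $\tau>0$, and the Poisson kernel
\[
P_\omega(\theta):=\sum_{n\in\zz}\omega^{|n|}e^{in\theta}=\frac{1-\omega^2}{1-2\omega\cos\theta+\omega^2},\qquad0<\omega<1.
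\]
Indeed, each of them is a constant multiple of $\exp(\sum_kc_k\cos k\theta)$ with $c_k\ge0$, so the kernel is a multiple of $\exp(2\sum_kc_k\cos ks\cos kt)$. The Villain weight $\sum_ne^{-n^2/2\tau}e^{in\theta}$ is also ferromagnetic. Its kernel is $f_0(s)f_0(t)+f_1(s)f_1(t)$, where $f_j(s)$ is the sum of $e^{-k^2/4\tau}e^{iks}$ over $k\equiv j$ modulo $2$. We note that
\begin{align}\label{pbounds}
\frac{1-\omega}2\le P_\omega\le\frac2{1-\omega}.
\end{align}

\begin{lmm}\label{ginibre}
Let $\Phi(\theta)=\prod_eu_e(\theta_e)$, where each $u_e$ is ferromagnetic. If $R$ is strictly positive and positive definite, then $\rho(\Phi R)\ge\rho(\Phi)$.
\end{lmm}
\begin{proof}
The difference $\rho(\Phi R)-\rho(\Phi)$ is a positive multiple of
\[
\int_\tor\int_\tor\Phi(\theta)R(\theta)\Phi(\theta')\bigl(\cos(a\cdot\theta)-\cos(a\cdot\theta')\bigr)\,d\theta\,d\theta'.
\]
Since $\tor$ is connected, the homomorphism $(s,t)\mapsto(s-t,s+t)$ maps $\tor^2$ onto itself, and so preserves Haar measure. After this substitution the integral is
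\[
2\int_\tor\int_\tor\Phi(s-t)\Phi(s+t)R(s-t)\sin(a\cdot s)\sin(a\cdot t)\,ds\,dt.
\]
This is nonnegative, because a product of positive semidefinite kernels is positive semidefinite.
\end{proof}

\begin{lmm}\label{deconv}
Let $u$ be ferromagnetic and real-analytic. There is an $\ve>0$ such that $\hat w/u$ is positive definite whenever $w$ is a positive, even, summable function on $\zz$ with $|\log w(n+1)-\log w(n)|\le\ve$ for all $n$.
\end{lmm}
\begin{proof}
The Fourier coefficients $c_k$ of $1/u$ are real and even, decay exponentially, and have sum $1/u(0)$. The $n$th coefficient of $\hat w/u$ is
\[
\sum_kc_kw(n-k)\ge w(n)\Bigl(\frac1{u(0)}-\sum_k|c_k|(e^{\ve|k|}-1)\Bigr),
\]
which is positive if $\ve$ is small enough.
\end{proof}

\section{Gradient models with rare defects}\label{comparesec}

Suppose that we are given numbers $\omega_e\in(0,1)$ for $e\in E$, and an even function $w_X:\zz^X\to[0,\infty)$ for each nonempty $X\subseteq E$. For $F\subseteq E$ and $n\in\zz^F$, define
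\begin{align}\label{wdef}
w^F(n):=\sum_{\mathcal X}\ \prod_{X\in\mathcal X}w_X(n|_X)\prod_{e\in F\setminus\bigcup\mathcal X}\omega_e^{|n_e|}.
\end{align}
The sum is over all families $\mathcal X$ of disjoint nonempty subsets of $F$, including the empty family. Put $w:=w^E$, and
\[
\|w_X\|:=\sum_{n\in\zz^X}w_X(n)(1+|n|_1)^2.
\]
In the following proposition, no bound is assumed on the ratio of $w_X(n)$ to $\prod_{e\in X}\omega_e^{|n_e|}$. This is what allows us to deal with tall cliffs.

\begin{prop}\label{compare}
Let $u$ be ferromagnetic and real-analytic. There is an $\omega_0<1$ such that for every $\omega\in[\omega_0,1)$ there are constants $B$ and $C$, independent of $E$, with the following property. Suppose that for all $e\in E$,
\begin{align}\label{hyp}
\omega_0\le\omega_e\le\omega\quad\text{and}\quad\sum_{X\ni e}B^{|X|}\|w_X\|\le1.
\end{align}
Then, for every primitive subgroup $\ml$:
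\begin{enumerate}
\item[(a)] For every $a\in\zz^E$,
\[
\rho\Bigl(\prod_eu(\theta_e)\Bigr)\le\frac{w(a+\ml)}{w(\ml)}\le1.
\]
\item[(b)] For every $a\in\rr^E$, we have $\sum_{n\in\ml}w(n)(a\cdot n)^2\le C|a|_2^2\,w(\ml)$.
\item[(c)] For every $X\subseteq E$, we have $0<\hat w^{E\setminus X}\le B^{|X|}\hat w$. Also, $\hat w(0)\le C^{|E|}$.
\end{enumerate}
\end{prop}

For complex numbers $z_X$, let $\Xi_F(z):=\sum_{\mathcal X}\prod_{X\in\mathcal X}z_X$, with the same range of summation as in \eqref{wdef}.

\begin{lmm}\label{doblmm}
Suppose that $\sum_{X\ni e}2^{|X|}|z_X|\le1$ for all $e$. Then $\Xi_F(z)\ne0$ for all $F$, and $|\Xi_F(z)/\Xi_{F\setminus e}(z)-1|\le1/2$ for all $e\in F$.
\end{lmm}
\begin{proof}
We have $\Xi_F=\Xi_{F\setminus e}+\sum_{e\in X\subseteq F}z_X\Xi_{F\setminus X}$. By induction on $|F|$, we may assume that $|\Xi_{F\setminus X}/\Xi_{F\setminus e}|\le2^{|X|-1}$. The claim follows.
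\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Take $\ve$ from Lemma \ref{deconv}. Put $\omega_0:=e^{-\ve/2}$, $\eta:=\ve/2$ and $P:=P_{\omega_0}$. The Fourier coefficients of $P+\eta$ satisfy the hypothesis of that lemma. So Lemma \ref{ginibre} gives
\begin{align}\label{annealed}
\rho\Bigl(\prod_e(P(\theta_e)+\eta)\Bigr)\ge\rho\Bigl(\prod_eu(\theta_e)\Bigr).
\end{align}
Next, let
\[
\zeta:=\min\Bigl\{\frac{(1-\omega_0)^2}2,\ \frac{1-\omega}4,\ \frac{\eta(1-\omega_0)(1-\omega)}{12}\Bigr\},\qquad p_e:=P_{\omega_e}-\zeta.
\]
By \eqref{pbounds}, $p_e\ge(1-\omega)/4$. Moreover, $p_e/P$ is positive definite. To see this, note that
\[
(1-\omega_0^2)\,p_e/P=(1+\omega_0^2-2\omega_0\cos\theta)\,p_e.
\]
The constant coefficient on the right is at least $(1-\omega_0)^2-2\zeta\ge0$. For $n\ne0$, the $n$th coefficient is at least $\omega_e^{|n|}(1-\omega_0\omega_e)(1-\omega_0/\omega_e)\ge0$.

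Take the Fourier transform of \eqref{wdef}, and substitute $P_{\omega_e}=p_e+\zeta$. Let $F$ consist of the elements covered by $\mathcal X$ together with those that receive the factor $\zeta$. We obtain
\begin{align}\label{marks}
\hat w(\theta)=\sum_{F\subseteq E}\zeta^{|F|}R_F(\theta)\prod_{e\notin F}p_e(\theta_e),
\end{align}
where $R_F(\theta)$ is $\Xi_F$ evaluated at $z_X=\zeta^{-|X|}\hat w_X(\theta)$. These $z_X$ are positive definite functions, so $R_F$ is positive definite. Take $B\ge2/\zeta$. Then Lemma \ref{doblmm} shows that $R_F>0$, and that $R_F\le\frac32R_{F\setminus e}$ for $e\in F$.

Thus every term in \eqref{marks} is positive. In particular $\hat w>0$, and \eqref{poisson} gives the upper bound in (a). After normalization, the terms define the law of a random pair $(F,\theta)$ with $\theta\in\tor$. Given $\theta$ and $F\setminus e$, the odds that $e\in F$ are at most
\[
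\frac{3\zeta/2}{(1-\omega)/4}\le\frac{\eta(1-\omega_0)}2.
\]
Define a second random pair $(F',\theta')$, with density proportional to $\eta^{|F'|}\prod_{e\notin F'}P(\theta'_e)$. Given $\theta'$ and $F'\setminus e$, the odds that $e\in F'$ are $\eta/P(\theta'_e)\ge\eta(1-\omega_0)/2$. Revealing the elements of $E$ one at a time, we can therefore couple the two sets so that $F\subseteq F'$.

Let $\rho_F:=\rho(\prod_{e\notin F}P(\theta_e))$. By Lemma \ref{ginibre}, $\rho_F$ is decreasing in $F$. Given $F$, the density of $\theta$ is $\prod_{e\notin F}P(\theta_e)$ times a strictly positive and positive definite function. So the same lemma gives $\ee(\cos(a\cdot\theta)\mid F)\ge\rho_F$. Hence
\[
\frac{w(a+\ml)}{w(\ml)}=\ee\cos(a\cdot\theta)\ge\ee\rho_F\ge\ee\rho_{F'}=\rho\Bigl(\prod_e(P(\theta_e)+\eta)\Bigr).
\]
Together with \eqref{annealed}, this proves (a).

For the remaining parts, write
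\[
\hat w^F(\theta)=\Xi_F(z(\theta))\prod_{e\in F}P_{\omega_e}(\theta_e),\qquad z_X(\theta):=\frac{\hat w_X(\theta)}{\prod_{e\in X}P_{\omega_e}(\theta_e)}.
\]
Let $\partial_a$ be the derivative in the direction $a$, and let $a_X:=\max_{e\in X}|a_e|$. There is a constant $C_1$, depending only on $\omega$, such that
\[
|\partial_a^jz_X|\le r_Xa_X^j\quad\text{for }j=0,1,2,\qquad\text{where }r_X:=C_1^{|X|}\|w_X\|.
\]
Increase $B$ so that $B\ge4C_1$ and $B\ge4/(1-\omega)$. Then Lemma \ref{doblmm} applies throughout the polydisc $|z_X|\le2r_X$. With \eqref{pbounds}, this proves (c).

On this polydisc, $f:=\log\Xi_E$ is analytic, and its partial derivatives satisfy $|\partial_Xf|=|\Xi_{E\setminus X}/\Xi_E|\le2^{|X|}$. Suppose that $|z_Y|\le r_Y$ for all $Y$. Apply Cauchy's estimate to $\partial_Xf$ along the direction $(r_Ys_Y)_Y$, with suitably chosen $|s_Y|=1$. This gives
\[
\sum_Yr_Y|\partial_Y\partial_Xf(z)|\le2^{|X|}.
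\]
By the chain rule and the inequality $2a_Xa_Y\le a_X^2+a_Y^2$, it follows that
\[
|\partial_a^2f(z(\theta))|\le2\sum_X2^{|X|}r_Xa_X^2\le|a|_2^2.
\]
Thus $|\partial_a^2\log\hat w|\le C|a|_2^2$. Finally,
\[
\sum_{n\in\ml}w(n)(a\cdot n)^2=-\int_\tor\partial_a^2\hat w\,d\theta\le-\int_\tor\hat w\,\partial_a^2\log\hat w\,d\theta\le C|a|_2^2\,w(\ml),
\]
which proves (b).
\end{proof}

\section{Counting surfaces}\label{countsec}

We return to the gauge theory. From now on $C$ denotes a constant that depends only on $G$ and $\beta$, and may change from line to line. We assume that $\lambda\le1$.

The numbers $v_\beta(k)$ are positive and even in $k$, and $v_\beta(0)=1$. There is a $\kappa>0$, depending on $G$ and $\beta$, such that $v_\beta(k)\le e^{-\kappa}$ for all $k\ne0$. Also, $v_\beta(1)\to1$ as $\beta\to\infty$. Since $\sum_kv_\lambda(k)\le e^\lambda$, and by the power series of the exponential,
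\begin{align}\label{vlambda}
\sum_{k\ne0}v_\lambda(k)\le2\lambda,\qquad v_\lambda(1)\ge\frac{\lambda}{2e}.
\end{align}

A chain $m$ with $\partial m=\gamma_b$ is determined by its horizontal faces. Let $m_x(z)$ be the flux through the face at height $z$ over the cell $x$, and let $\bar m_x(z):=\sum_{z'\le z}m_x(z')$. Suppose that the link $e$ borders the cells $x$ and $y$. Then the flux through the vertical face over $e$ between heights $z$ and $z+1$ is, up to orientation,
\begin{align}\label{wall}
\bar m_x(z)-\bar m_y(z).
\end{align}
If $e$ is a boundary link of $\Lambda$ and $y$ is the outer cell, then $\bar m_y(z)$ must be replaced by $\bar m_y(z)+1_{\{z\ge b(e)\}}$. It follows that $\sum_zm_x(z)$ is $1$ for cells in $\Lambda$ and $0$ for the others.

Conversely, any finitely supported family $(m_x)$ with these sums defines a chain with boundary $\gamma_b$. Indeed, $\partial m-\gamma_b$ is then a finite cycle made of vertical edges, and so it vanishes. Closed chains are described in the same way, with all sums equal to $0$ and no boundary term.

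Let $H(m)$ and $V(m)$ be the numbers of horizontal and vertical faces of $m$. By a {\it pin} we mean a horizontal face or a horizontal edge. A {\it patch} is a finite connected union of pins and vertical faces, in which the top and bottom edges of every maximal vertical stack of faces are contained in pins. By \eqref{wall}, a connected closed chain is a patch. So is a connected chain with boundary $\gamma_b$, if the horizontal edges of $\gamma_b$ are counted as pins.

\begin{lmm}\label{count}
Fix a lattice point $o$. For a set $\Pi$ of pins, let $V_\Pi$ be the least number of vertical faces in a patch that contains $o$ and has $\Pi$ as its set of pins, with $V_\Pi=\infty$ if there is none. Then for every $j\ge1$,
\[
\sum_{|\Pi|=j}e^{-\kappa V_\Pi/2}\le C^j.
\]
\end{lmm}
\begin{proof}
Take such a patch with $V_\Pi$ vertical faces. Consider the graph formed by the edges of its pins and the vertical edges of its vertical faces. This graph is connected, because the two sides of each stack are joined through a pin. So there is a walk from $o$ that traverses each of its edges twice. The walk has at most $8j$ horizontal steps and at most $4V_\Pi$ vertical steps.

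For each horizontal step, record three things: its direction, the net vertical displacement since the previous horizontal step, and which of the three pins containing that edge belong to $\Pi$. These records determine $\Pi$. Hence the sum is at most
\[
\sum_{i\le8j}\Bigl(32\sum_{k\in\zz}e^{-\kappa|k|/8}\Bigr)^i\le C^j.\qedhere
\]
\end{proof}

A {\it bubble} is the union of the faces of a nonzero connected closed chain. Its weight $q$ is the total weight of the closed chains with exactly those faces. By Lemma \ref{count} and \eqref{vlambda}, for every $K\ge0$,
\begin{align}\label{bubbles}
\sum_{\text{bubbles }m\ni o}q(m)e^{\kappa V(m)/2+(K+1)H(m)}\le\sum_{j\ge2}(C\lambda e^{K+1})^j.
\end{align}

The denominator in \eqref{flux} is the partition function of a gas of disjoint bubbles. We use the theorem of Koteck\'y and Preiss \cite{kp}, which says the following. Suppose that nonnegative functions $a$ and $d$ satisfy
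\[
\sum_{m'\text{ meeting }m}q(m')e^{a(m')+d(m')}\le a(m)\quad\text{for all }m.
\]
Then the logarithm of the partition function of any finite collection of bubbles is $\sum_c\phi(c)$. The sum is over the {\it clusters} $c$ in the collection, which are the sets of bubbles with connected union. The real number $\phi(c)$ depends only on the weights and intersection pattern of $c$. Moreover,
\[
\sum_{c\text{ meeting }m}|\phi(c)|\exp\Bigl(\sum_{m'\in c}d(m')\Bigr)\le a(m).
\]

Fix $0<\alpha\le\min\{1,\kappa/8\}$ and $K\ge1$. Take $a=\alpha(H+V)$ and $d=KH$, and include single faces as bubbles of weight zero. By \eqref{bubbles}, the hypothesis holds if $\lambda$ is small enough, depending on $G$, $\beta$, $\alpha$ and $K$. Writing $H(c):=\sum_{m\in c}H(m)$, we obtain for every face $p$
\begin{align}\label{kpbound}
\sum_{c\text{ meeting }p}|\phi(c)|e^{KH(c)}\le\alpha.
\end{align}

A chain with boundary $\gamma_b$ has one component $\Gamma$ that contains $\gamma_b$. Its other components are closed, and disjoint from $\Gamma$. Therefore
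\begin{align}\label{gammasum}
W(b)=\sum_\Gamma q(\Gamma)\exp\Bigl(-\sum_{c\text{ meeting }\Gamma}\phi(c)\Bigr),
\end{align}
where $\Gamma$ runs over connected chains with boundary $\gamma_b$. Here and below, chains and clusters lie in $\Delta\times\rr$. The passage to the limit $M\to\infty$ is justified by dominated convergence: each term is at most $q(\Gamma)e^{\alpha(H(\Gamma)+V(\Gamma))}$, which is summable for small $\lambda$ by Lemma \ref{count}. When $b=0$, the terms of \eqref{gammasum} are proportional to the law of the flux surface.

\section{The flux surface as a height function}\label{heightsec}

Let $E$ be the set of links of $\Lambda$, including the boundary links, each with a fixed orientation. For an integer-valued function $h$ on the cells of $\Lambda$, let $\nabla_bh(e)$ be the value of $h$ to the left of $e$ minus its value to the right. For a boundary link, use $b(e)$ as the value on the outer side. The goal of this section is the following representation.

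\begin{prop}\label{repr}
Let $\beta>0$, $0<\alpha\le\min\{1,\kappa/8\}$ and $B\ge1$. For all sufficiently small $\lambda$, uniformly in $\Lambda\subseteq\Delta$, there is a weight $w$ of the form \eqref{wdef}, with
\[
e^{-\alpha}v_\beta(1)\le\omega_e\le v_\beta(1),\qquad\sum_{X\ni e}B^{|X|}\|w_X\|\le1,
\]
and a number $0<Z\le(2\lambda)^{LT}$, such that for every $b$,
\[
W(b)=Z\sum_hw(\nabla_bh).
\]
For $b=0$, the terms of this sum are proportional to the law of the heights of the flux surface.
\end{prop}

We first make all weights nonnegative. For a face $p$, let $\alpha_p:=\sum_{c\text{ meeting }p}|\phi(c)|$. This is at most $\alpha$, and is invariant under vertical translations. Let $N_c(\Gamma)$ be the number of faces of $\Gamma$ that meet $c$, and put
\[
\psi_c(\Gamma):=|\phi(c)|N_c(\Gamma)-\phi(c)1_{\{N_c(\Gamma)>0\}}.
\]
Then $0\le\psi_c\le2|\phi(c)|N_c$. The term of $\Gamma$ in \eqref{gammasum} equals
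\begin{align}\label{decorated}
\prod_{p\in\Gamma}v_{\beta_p}(m_p)e^{-\alpha_p}\ \sum_{\md}\prod_{c\in\md}(e^{\psi_c(\Gamma)}-1),
\end{align}
where $m_p$ are the fluxes of $\Gamma$, and $\md$ runs over finite sets of clusters that meet $\Gamma$.

Let $N_x$ be the number of horizontal faces of $\Gamma$ over the cell $x$. For each $x$ in $\Lambda$, we also sum over the choice of one of these faces, with weight $1/N_x$, and call its height $h_x$. Thus $W(b)$ is a sum of nonnegative weights over triples $(\Gamma,\md,h)$.

A cell $x$ is {\it regular} if it lies in $\Lambda$ and $N_x=1$, or lies outside $\Lambda$ and $N_x=0$. An irregular cell has $N_x\ge2$. The {\it defects} of a triple are its irregular cells and the members of $\md$.

For any cell $x$, let $x^*$ be the nearest cell of $\Lambda$. Let $S(x)$ be the set of links bordering the cells of $\Lambda$ within $\ell^\infty$ distance $1$ of $x^*$. Then $|S(x)|\le24$. If $x$ and $y$ are within distance $1$, then so are $x^*$ and $y^*$, and hence $S(x)$ meets $S(y)$. The {\it support} of an irregular cell $x$ is $S(x)$. The support of a cluster is the union of $S(x)$ over the cells $x$ below its horizontal faces.

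Divide the defects into classes, by taking the transitive closure of the relation of having overlapping supports. Take one class, and let $X$ be the union of its supports. The {\it piece} $\xi$ of this class consists of:
\begin{itemize}
\item its irregular cells $x$, with their functions $m_x$, and its clusters;
\item the heights $h_x$ of the cells of $\Lambda$ that border $X$;
\item the heights $b(e)$ of the boundary links in $X$.
\end{itemize}
The cells and boundary links in the last two items are the vertices of a graph whose edges are the links of $X$. This graph is connected, because the same is true for each $S(x)$. So the restriction $n(\xi)$ of $\nabla_bh$ to $X$ determines their heights up to a common translation.

Let $\Gamma_\xi$ be the union of the following:
\begin{itemize}
\item the horizontal faces of $\Gamma$ over the cells listed above;
\item the edges of $\gamma_b$ over the boundary links in $X$;
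\item the vertical faces of $\Gamma$ over links that lie in $X$ or border an irregular cell of the class.
\end{itemize}
An irregular cell that borders $X$, or is adjacent to an irregular cell of the class, belongs to the class. So by \eqref{wall}, $\Gamma_\xi$ is determined by $\xi$. The definition of $S(x)$ also gives the following locality property.
\begin{enumerate}
\item[(L)] Let $x$ be an irregular cell of the class, or a cell below a horizontal face of one of its clusters. Then every face of $\Gamma$ that meets the closed column $x\times\rr$ belongs to $\Gamma_\xi$.
\end{enumerate}
In particular, $\psi_c(\Gamma)$ is determined by $\xi$ for each cluster $c$ in the class. These definitions make sense even if $\Gamma$ is not connected. The next lemma shows that connectedness is a condition on each piece separately.

\begin{lmm}\label{connlmm}
A chain $\Gamma$ with boundary $\gamma_b$ is connected if and only if $\Gamma_\xi$ is connected for each of its pieces.
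\end{lmm}
\begin{proof}
Suppose that every $\Gamma_\xi$ is connected. A link of $\Lambda$ that lies in no support has a single pin on each side, and the two pins are joined by the vertical faces over it, or meet directly. For any other link of $\Lambda$, the pins on both sides lie in one $\Gamma_\xi$. Every face over a cell or link outside $\Lambda$ also lies in some $\Gamma_\xi$. Hence $\Gamma$ is connected.

Conversely, suppose that $\Gamma$ is connected, and take a component $\mathcal C$ of some $\Gamma_\xi$. For a cell $y$, let $f(y)$ be the total flux of the horizontal faces of $\mathcal C$ over $y$. Take a link that lies in $X$ or borders an irregular cell of the class. The heights at which \eqref{wall} vanishes divide the pins along this link into connected blocks, and each block has equal total flux on its two sides. So $f$ takes equal values on the two sides of the link. For a boundary link of $\Lambda$, we must add $1$ on the outer side if $\mathcal C$ contains the corresponding edge of $\gamma_b$.

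Moving directly away from $\Lambda$ until we reach a regular cell, we see that $f=0$ outside $\Lambda$. Hence $f$ is constant on the connected graph described above, if its value at a boundary link is taken to be the indicator that $\mathcal C$ contains the edge of $\gamma_b$.

This graph contains a regular cell or a boundary link. Otherwise every link bordering one of its cells would lie in $X$, and we would have $X=E$. Such a vertex carries exactly one pin. So exactly one component has $f\ne0$, and that component contains all the regular faces and all the edges of $\gamma_b$ in $\Gamma_\xi$.

Any other component has pins only over irregular cells of the class, and therefore lies in their closed columns. By (L), it meets no other face of $\Gamma$. This is impossible, since $\Gamma$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition \ref{repr}]
For a cell $x$ of $\Lambda$, put $t_x:=v_\lambda(1)e^{-\alpha_p}$, where $p$ is any horizontal face over $x$. For $e\in E$, put $\omega_e:=v_\beta(1)e^{-\alpha_p}$, where $p$ is any vertical face over $e$. Let $Z:=\prod_xt_x$. By \eqref{vlambda}, $Z\le(2\lambda)^{LT}$.

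Define $\wt(\xi)$ as the product of the following factors:
\begin{itemize}
\item $v_{\beta_p}(m_p)e^{-\alpha_p}$, for each vertical face of $\Gamma_\xi$ and each horizontal face over an irregular cell of $\xi$;
\item $1/(N_xt_x)$, for each irregular cell of $\xi$ in $\Lambda$;
\item $e^{\psi_c}-1$, for each cluster of $\xi$.
\end{itemize}
By \eqref{decorated}, the weight of a triple is $Z\prod_\xi\wt(\xi)$, times $\omega_e^{|\nabla_bh(e)|}$ for each link $e$ that lies in no support.

Now consider all possible pieces with a given set $X$, with arbitrary heights on the boundary links, and with $\Gamma_\xi$ connected. Identify pieces that differ by a vertical translation. Let
\[
w_X(n):=\sum_{\xi:\ n(\xi)=n}\wt(\xi).
\]
This does not depend on $b$. It is even, by reflection in a horizontal plane.

Given $b$ and $h$, take pieces with disjoint sets $X$, each satisfying $n(\xi)=\nabla_bh|_X$. Each can be placed in exactly one way so as to agree with $h$ and $b$. No irregular cell of one piece borders the set $X$ of another. Declaring all remaining cells regular, we obtain a triple whose pieces are the given ones. Its surface is connected, by Lemma \ref{connlmm}. Every triple arises in this way exactly once. This proves the formula for $W(b)$ and the statement about the law of $h$.

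It remains to bound the weights. For a piece $\xi$, let $I$ be the number of horizontal faces over its irregular cells, and let $D$ be the sum of $H(c)$ over its clusters. Let $V$ be the number of vertical faces of $\Gamma_\xi$, and put $j:=I+D\ge1$. Then $|X|\le24j$, and $\Gamma_\xi$ is a patch with at most $I+2|X|\le49j$ pins. We will show that for any $B'\ge1$, if $K$ is large and then $\lambda$ is small,
\begin{align}\label{piecesum}
\sum_{\xi:\ e\in X}\wt(\xi)\,(B')^{|X|}e^{I+\kappa V/4}\le1\quad\text{for all }e\in E.
\end{align}
Since $\Gamma_\xi$ is connected, $|n(\xi)|_1\le|X|V$. So $(1+|n(\xi)|_1)^2\le C^{|X|}e^{\kappa V/4}$, and \eqref{piecesum} with $B'=CB$ completes the proof.

Fix $I$ and $D$. Fix the translation by setting $h_x=0$ for one cell $x$ of $\Lambda$ that borders $e$. We first sum over the clusters, keeping everything else fixed. Since $s(e^\psi-1)\le e^{s\psi}-1$ for $s\ge1$ and $\psi\ge0$, inequality \eqref{kpbound} gives
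\[
\sum_{\md}\prod_{c\in\md}e^{KH(c)}(e^{\psi_c}-1)\le\exp\Bigl(\sum_ce^{KH(c)}\psi_c(\Gamma_\xi)\Bigr)\le e^{2\alpha(49j+V)}.
\]
Thus the clusters contribute at most $C^je^{-KD}e^{\kappa V/4}$. The vertical faces contribute at most $e^{-\kappa V}$. Including the factor $e^{\kappa V/4}$ in \eqref{piecesum}, we are left with $e^{-\kappa V/2}\le e^{-\kappa V_\Pi/2}$, where $\Pi$ is the set of pins.

Next, fix $\Pi$. There are at most $C^j$ choices of $X$. The factors $1/N_x$ compensate for the choices of $h_x$. There are at most $I/2$ irregular cells, so by \eqref{vlambda} the sum over their fluxes, with the factors $1/t_x$, is at most $(C\lambda)^{I/2}$. Finally, sum over $\Pi$ using Lemma \ref{count}. We find that the left side of \eqref{piecesum} is at most
\[
\sum_{I+D\ge1}\bigl(C(B')^{24}\bigr)^{I+D}(C\lambda)^{I/2}e^{-KD}.
\]
The constant $C$ does not depend on $K$. So this is at most $1$ if $K$ is large enough and $\lambda$ is small enough.
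\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

We use two consequences of the work of Fr\"ohlich and Spencer \cite{fs}. Both hold for every sufficiently large $\tau$, and we fix such a $\tau$.

First, let $c_S(x,y)$ be the expectation of $\cos(\vartheta_x-\vartheta_y)$ in the XY model on a finite graph $S$, with free boundary and edge weight $e^{\tau\cos(\vartheta_x-\vartheta_y)}$. On $\zz^2$, this correlation does not decay exponentially. By the Lieb--Rivasseau inequality \cite{lieb, rivasseau}, it follows that for every box $Q_r=[-r,r]^2$ with $r\ge1$,
\begin{align}\label{lieb}
\sum_{y\in\partial Q_r}c_{Q_r}(0,y)\ge1,
\end{align}
where $\partial Q_r$ consists of the $8r$ boundary vertices. (See also \cite{vel}.)

Second, consider the discrete Gaussian model, with edge weight $e^{-n^2/2\tau}$ and zero boundary condition, in a square of side $2r+1$. Then
\begin{align}\label{fsvar}
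\text{the variance of the central height is at least }c\log r
\end{align}
for large $r$, where $c>0$. Detailed accounts are given in \cite{kpeled, wirth}.

We now choose the parameters. Apply Proposition \ref{compare} to the XY weight and to the Villain weight with this $\tau$, and let $\omega_0$ be the larger of the two resulting numbers. Choose $\beta_0$ so that $v_\beta(1)\ge\sqrt{\omega_0}$ for all $\beta\ge\beta_0$. Given such a $\beta$, take $\omega=v_\beta(1)$, and let $B$ be the larger of the two resulting constants. Apply Proposition \ref{repr} with this $B$, and with $\alpha$ so small that $e^{-\alpha}\ge\sqrt{\omega_0}$. Then \eqref{hyp} holds for all sufficiently small $\lambda$.

Let $\ml_0$ be the set of all $\nabla_0h$. This is the group of integer flows on the graph $\Lambda$ with zero divergence, so it is primitive. The corresponding torus consists of the gradients of angles $\vartheta$ on the vertices of $\Lambda$. For any fixed $h$, Proposition \ref{repr} says that
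\begin{align}\label{wcoset}
W(b)=Z\,w(\nabla_bh+\ml_0).
\end{align}
Part (a) of Proposition \ref{compare} gives $0<W(b)\le W(0)$. Since $|E|\le4LT$, part (c) gives
\[
W(0)\le Z\hat w(0)\le(C\lambda)^{LT}.
\]
Decreasing $\lambda_0$ if necessary, we obtain \eqref{area}.

\begin{lmm}\label{striplmm}
Let $S=[0,T]\times[-r,r]$, where $r\ge1$. Then
\[
c_S((0,0),(T,0))\ge e^{-Cr}(8r)^{-T/r}.
\]
\end{lmm}
\begin{proof}
By Lemma \ref{ginibre}, $c_S$ is increasing in $S$. Also,
\begin{align}\label{super}
c_S(x,z)\ge c_S(x,y)c_S(y,z).
\end{align}
To see this, rotate so that $\vartheta_y=0$. The expectation of $\cos\vartheta_x\cos\vartheta_z$ is at least the right side of \eqref{super}, by Ginibre's inequality \cite{ginibre}. The expectation of $\sin\vartheta_x\sin\vartheta_z$ is nonnegative, because given all the cosines, the signs of the sines form a ferromagnetic Ising model.

By \eqref{lieb} and symmetry, some point $y$ on the right side of $Q_r$ has $c_{Q_r}(0,y)\ge1/8r$. Reflecting in that side and using \eqref{super}, we get
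\[
c_S((t,0),(t+2r,0))\ge(8r)^{-2}\quad\text{for }r\le t\le T-3r.
\]
We can go from $(0,0)$ to $(T,0)$ by at most $T/2r$ such steps and at most $4r$ single edges. The correlation across a single edge is bounded below by a positive constant. The claim now follows from \eqref{super}.
\end{proof}

Let $b$ be a staircase. In \eqref{wcoset}, take for $h$ the same staircase, extended to the cells of $\Lambda$. Then $\nabla_bh$ is a unit flow along each of the lines at $y_1,\ldots,y_k$. By part (a) of Proposition \ref{compare}, $W(b)/W(0)$ is at least the expectation of
\[
\cos\Bigl(\sum_{i=1}^k\bigl(\vartheta_{(T,y_i)}-\vartheta_{(0,y_i)}\bigr)\Bigr)
\]
in the XY model on $\Lambda$.

Put $r:=\lfloor(\ell-1)/2\rfloor$, so that $\ell/4\le r<\ell/2$. The strips $[0,T]\times[y_i-r,y_i+r]$ are disjoint and lie in $\Lambda$. By Lemma \ref{ginibre}, deleting all links outside these strips can only decrease the expectation. It then factorizes over the strips, and Lemma \ref{striplmm} gives \eqref{kink}. This completes the proof of Theorem \ref{main1}.

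\section{Proof of Theorem \ref{main2}}

Keep the parameters of the previous section. Let $\ml_x$ be the set of all $\nabla_0h$ with $h_x=0$. This subgroup is primitive, and the event $\{h_x=k\}$ corresponds to one of its cosets. Let $\pp_0$ be the law of the discrete Gaussian model on the cells of $\Lambda$, with zero boundary condition. Part (a) of Proposition \ref{compare}, applied to $\ml_x$ and the Villain weight, gives
\[
\frac{\pp_0(h_x=k)}{\pp_0(h_x=0)}\le\frac{\pp(h_x=k)}{\pp(h_x=0)}\le1\quad\text{for all }k.
\]
Summing the first inequality over $k$, we deduce that
\begin{align}\label{maxprob}
\max_k\pp(h_x=k)=\pp(h_x=0)\le\pp_0(h_x=0).
\end{align}

Replacing the Villain weight on a link by the constant $1$ forces the gradient across that link to vanish. By Lemma \ref{ginibre}, this decreases each ratio $\pp_0(h_x=k)/\pp_0(h_x=0)$, and so increases $\pp_0(h_x=0)$. We may therefore replace $\Lambda$ on the right of \eqref{maxprob} by a square centered at $x$, with side comparable to $r$.

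In the discrete Gaussian model, the law of $h_x$ is symmetric and log-concave \cite[Lemma 8.2.4]{sheffield}. A symmetric log-concave distribution on $\zz$ with mass $p$ at the origin has variance at most a universal constant times $p^{-2}$. So \eqref{fsvar} gives $\pp_0(h_x=0)\le C/\sqrt{\log r}$. This proves the first assertion of the theorem. For large $r$, it also shows that $|h_x|\ge c\sqrt{\log r}$ with probability at least $1/2$, which gives the lower bound on $\ee(h_x^2)$.

For the upper bound, let $\mathcal G_x$ be the Green's function with pole $x$ of the discrete Laplacian on the cells of $\Lambda$, with zero boundary condition. Put $a:=\nabla_0\mathcal G_x$. Summation by parts gives $h_x=a\cdot\nabla_0h$ and $|a|_2^2=\mathcal G_x(x)$. Comparison with a half-plane shows that $\mathcal G_x(x)\le C\log r$. Part (b) of Proposition \ref{compare}, applied to $\ml_0$, now gives $\ee(h_x^2)\le C\log r$. This completes the proof of Theorem \ref{main2}.

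\section{Proof of Corollary \ref{ising}}

Take $G=\zz_2$ and $\Delta=\Lambda$. Define $\beta$ and $\lambda$ by
\[
\tanh\beta=e^{-2J},\qquad\tanh\lambda=e^{-2J'}.
\]
Then $v_\beta(1)=e^{-2J}$ and $v_\lambda(1)=e^{-2J'}$. So the faces that separate opposite spins form exactly the random chain of Section 2.2, and $\Gamma$ is the Ising interface. Small $J$ and large $J'$ correspond to $\beta\ge\beta_0$ and $\lambda\le\lambda_0$. Thus Theorem \ref{main2} applies.

The ratio $W(b)/W(0)$ for a staircase with one step is the ratio of the partition functions with and without a step in the boundary condition. It is at most $1$. Taking $T=L$, a step in the middle, and $\ell=\lfloor\sqrt L\rfloor$ in \eqref{kink}, we see that it is at least $\exp(-C\sqrt L\log L)$. Hence the step free energy is zero.

A bubble that encloses a given cube has a horizontal face directly above that cube, at a distance no greater than its number of vertical faces. By \eqref{bubbles}, the total weight of these bubbles is less than $1/2$ if $\lambda$ is small. So the Peierls argument gives $\mu^+\ne\mu^-$.

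We next show that the interface leaves every bounded set. Consider the random triple $(\Gamma,\md,h)$ of Section \ref{heightsec}. The probability that it has a given piece $\xi$, up to vertical translation, is
\[
\wt(\xi)\,\frac{\int_\tor e^{in(\xi)\cdot\theta}\,\hat w^{E\setminus X}(\theta)\,d\theta}{\int_\tor\hat w(\theta)\,d\theta}\le\wt(\xi)B^{|X|},
\]
by part (c) of Proposition \ref{compare}. Let $V_e$ be the number of vertical faces of $\Gamma$ over a link $e$. If $e$ lies in no support, then $V_e=|\nabla_0h(e)|$, whose second moment is bounded by part (b). With \eqref{piecesum}, this shows that $V_e$ and $N_x$ are tight, uniformly in $\Lambda$, $e$ and $x$.

Fix a box $Q\subseteq\rr^3$ centered at the origin, and a number $R$. Suppose that $\Gamma$ meets $Q$, and that $V_e\le R$ and $N_x\le R$ for all $e$ and $x$ within distance $2$ of the projection of $Q$. Then $\Gamma$ has a horizontal face over one of these cells $x$, at a height within $R+1$ of the heights in $Q$. This face is the one selected to define $h_x$ with probability at least $1/R$. By Theorem \ref{main2}, the probability of the event just described therefore tends to zero as $\Lambda\uparrow\rr^2$. Letting $R\to\infty$, we conclude that
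\begin{align}\label{leaves}
\mu_\Lambda(\Gamma\text{ meets }Q)\to0.
\end{align}

Finally, condition on an interface $\Gamma$ that does not meet $Q$. This fixes the spins in the cubes that touch $\Gamma$, and places no condition on the others. So the spins well inside $Q$ are distributed as in an Ising model whose boundary condition is all plus or all minus, on a domain containing $Q$ less a layer of width one. The two signs are equally likely, by reflection in height $0$ combined with a spin flip. By the FKG inequality, these measures converge to $\mu^+$ and $\mu^-$ as $Q$ grows, uniformly in the domain. Together with \eqref{leaves}, this proves that $\mu_\Lambda\to\frac12(\mu^++\mu^-)$, and completes the proof.

\end{document}
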